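\documentclass[12pt,leqno,intlimits]{amsart}
\usepackage{amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{quest}[thm]{PROBLEM}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathfrak H}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Two-term Weyl law and geodesic flow on Alexandrov spaces}
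\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any compact Alexandrov space the deviation of the eigenvalue counting function from Weyl's two-term formula is bounded by an integral over the periodic geodesics, with the optimal constant. In particular, the theorems of Duistermaat--Guillemin and Ivrii hold under a lower curvature bound alone, with no smoothness.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and application}
Kapovitch, Lytchak and Petrunin \cite{KLP} studied two objects on an Alexandrov space: the mm-boundary, which records the first-order defect in the average volume of small balls, and the geodesic flow. Bru\`e, Mondino and Semola \cite{BMS} identified the mm-boundary with a multiple of the boundary measure. Together these papers show that, in the absence of boundary, the flow exists almost everywhere and preserves the Liouville measure. On a smooth manifold, the same two objects govern the second term in Weyl's law. This suggests the following question.
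\begin{itemize}
\item Do the boundary and the geodesic flow of an Alexandrov space control the second term in the distribution of its eigenvalues?
\end{itemize}

We show that they do, on every compact Alexandrov space. Let $N(\la)$ be the number of eigenvalues of $-\Delta$ not exceeding $\la^2$, and set $c_n=\omega_n/(2\pi)^n$, where $\omega_n$ is the volume of the unit ball in $\R^n$. Throughout, $n\ge2$. The simplest case of our result is the following.

\begin{thm}\label{thmfirst}
Let $X$ be a closed convex hypersurface in $\R^{n+1}$. If the directions of closed geodesics have Liouville measure zero, then
\[N(\la)=c_n\cdot\vol X\cdot\la^n+o(\la^{n-1}).\]
\end{thm}

By \cite{Gru}, the hypothesis holds for a Baire-typical convex surface in $\R^3$. On such a surface a typical point is not interior to any geodesic \cite{Zam}, so the usual construction of the wave kernel is not available.

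\subsection{The second term}
Let $X$ be a compact $n$-dimensional Alexandrov space with curvature bounded below, and let $\vol=\mathcal H^n$. If $\partial X\neq\varnothing$, let $N^+$ and $N^-$ count the Neumann and Dirichlet eigenvalues, that is, those of the even and odd eigenfunctions on the double of $X$. Otherwise set $N^\pm=N$.

The Liouville measure $\M$ on the unit tangent bundle $\Sigma X$ is the product of $\vol$ and the standard measure on the unit sphere. Almost every $\xi\in\Sigma X$ starts a complete geodesic or, if there is a boundary, a billiard trajectory. The latter is the projection of a geodesic in the double; see \cite[Section 3.6]{KLP}. Let $T(\xi)\in(0,\infty]$ be its least period.

\begin{thm}\label{thmmain}
For any compact $n$-dimensional Alexandrov space $X$,
\begin{multline*}
\limsup_{\la\to\infty}\ \la^{1-n}\Big|N^\pm(\la)-c_n\vol X\cdot\la^n\mp\tfrac14c_{n-1}\mathcal H^{n-1}(\partial X)\cdot\la^{n-1}\Big|\\
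\le\frac1{(2\pi)^n}\int_{\Sigma X}\frac{\pi}{T}\,d\M<\infty .
\end{multline*}
\end{thm}

\begin{cor}\label{weylconj}
If the periodic directions have Liouville measure zero, then
\[N^\pm(\la)=c_n\vol X\cdot\la^n\pm\tfrac14c_{n-1}\mathcal H^{n-1}(\partial X)\cdot\la^{n-1}+o(\la^{n-1}).\]
\end{cor}

This contains Theorem \ref{thmfirst}. By \cite[Theorem 1.3]{BMS}, the second coefficient is a fixed multiple of the mass of the mm-boundary.

\subsection{Relation to earlier work}
For smooth closed manifolds, the remainder $O(\la^{n-1})$ is due to Levitan, Avakumovi\'c and H\"ormander \cite{Hor}. Corollary \ref{weylconj} is due to Duistermaat and Guillemin \cite{DG} in the smooth closed case, and to Ivrii \cite{Ivr} for smooth manifolds with boundary. The smooth case of Theorem \ref{thmmain} follows from the work of Gureev and Safarov; see \cite[Section 1.7]{SV}. The extensions to irregular coefficients by Zielinski and by Bronstein and Ivrii \cite{BI} assume a metric better than $C^1$; see the account in \cite{Mik}. Frank and Larson \cite{FL} proved two-term asymptotics on Lipschitz domains in $\R^n$ for Riesz means of positive order. For Alexandrov spaces, the leading term was obtained in \cite{AHT,ZZ19}. Their metric tensor is discontinuous in general, and the singular set may be dense.

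\subsection{Idea of the proof}
The second term is sensitive to about $\la^{n-1}$ eigenfunctions. Thus we may ignore any subspace whose dimension is a small multiple of $\la^{n-1}$. Using harmonic coordinates on a hierarchy of balls, constructed as in \cite{BNS,BMS}, we show that outside such a subspace eigenfunctions obey the same pointwise bounds as on a smooth manifold. The tool is a Morawetz multiplier; compare \cite{PV}.

A commutator identity, related to the sum rules of Harrell and Stubbe \cite{HS}, then expresses $N(\la)$ through its Riesz mean. The error involves only pairs of eigenvalues on opposite sides of $\la$, and essentially only pairs close to $\la$.

To study this error we let $\la\to\infty$ in a frequency window of bounded width. In the limit, the wave group moves semiclassical measures \cite{Ger} along weak solutions of the geodesic equation; compare \cite{BDL} for $C^1$ metrics. The lower curvature bound makes almost all such solutions quasi-geodesics. By \cite{KLP,BMS}, they are then geodesics. Hence only periodic geodesics can contribute to traces.

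\subsection{Examples}
\begin{ex}
On the unit sphere $T=2\pi$, and the right hand side in Theorem \ref{thmmain} equals $1/(n-1)!$. The jumps of $N$ are asymptotic to $2\la^{n-1}/(n-1)!$. Thus the constant is optimal in every dimension.
\end{ex}

\begin{ex}
Suppose the gaps between the square roots of consecutive eigenvalues of $X$ do not tend to zero. Then, by Corollary \ref{weylconj}, the periodic directions have positive measure.
\end{ex}

\subsection{Structure of the paper}
Section \ref{sec:prelim} fixes notation and recalls known facts. The geometric construction is in Section \ref{sec:dec}, the eigenfunction estimates are in Section \ref{sec:eig}, and the commutator identity is in Section \ref{sec:sum}. In Section \ref{sec:flow} we identify the limit of the wave group. Theorem \ref{thmmain} is proved in Section \ref{sec:trace}, and Section \ref{sec:final} lists some problems.

\section{Preliminaries}\label{sec:prelim}
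\subsection{Alexandrov spaces}\label{subsec:alex}
We refer to \cite{BGP} for the basic theory, and rescale so that the curvature is $\ge-1$. The double of an Alexandrov space is an Alexandrov space without boundary \cite{Per}. \emph{From now on $X$ has no boundary}: it is either the original space or its double. In the second case, $\iota$ denotes the reflection and $\partial$ its fixed set. Constants in $\lesssim$ may depend on $X$.

By \cite[Theorem 1.6]{KLP} and \cite[Theorem 1.2]{BMS}, almost every $\xi\in\Sigma X$ is tangent to a unique complete geodesic $\gamma_\xi$. The geodesic flow $\phi_t$ is measurable and preserves $\M$. The period $T(\xi)$ is the least $t>0$ with $\phi_t\xi=\xi$ or, on a double, with $\phi_t\xi\in\{\xi,\iota\xi\}$. Every point has a neighborhood carrying a strictly concave function \cite[Section 7]{Pet07}, and such a neighborhood contains no closed geodesic. Hence $T>T_0$ for some $T_0>0$.

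Up to a null set, $X$ is a disjoint union of open sets with $2$-bi-Lipschitz charts. We identify this union with an open set $\Omega\subset\R^n$ carrying a measurable metric $g$. Lipschitz functions are differentiable almost everywhere. Almost everywhere, $-\nabla d(q,\cdot)$ is the direction of the unique shortest path to $q$; see \cite{OS,KMS}.

On a double we have, by \cite[Theorem 1.4]{BNS},
\begin{equation}\label{eq:strip}
\vol\big(B(\partial,s)\cap B(p,r)\big)\lesssim s\,r^{n-1}\qquad(s\le r).
\end{equation}
Moreover, $\mathcal H^{n-1}$-almost every point of $\partial$ has neighborhoods with $(1+\eps)$-bi-Lipschitz charts taking $\iota$ to a Euclidean reflection, for any $\eps>0$.

\subsection{Calculus}\label{subsec:calc}
The space $(X,d,\vol)$ is $\mathrm{RCD}(1-n,n)$ \cite{Pet11,ZZ10}. Set $H=-\Delta$ and $P_t=e^{-tH}$. We use the following facts.
\begin{enumerate}
\item Balls of radius $r\le1$ have volume comparable to $r^n$, and the $(1,1)$-Poincar\'e inequality holds.
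\item For $t\le1$, the heat kernel satisfies $p_t(y,z)\lesssim t^{-n/2}e^{-d(y,z)^2/5t}$, and $|\nabla P_tu|^2\lesssim t^{-1}P_t(u^2)$ \cite{JLZ,AGS}. The wave equation has propagation speed at most $1$ \cite{Sik}.
\item Heat kernels are continuous under non-collapsed convergence, and $N(\la)\sim c_n\vol X\cdot\la^n$ \cite{AHT}.
\item Let $\D$ be the space of Lipschitz functions with bounded Laplacian; it contains the eigenfunctions. Any $x\in\D$ has a Hessian, with trace $\Delta x$ and $\|\Hess x\|_2\lesssim\|\Delta x\|_2+\|\nabla x\|_2$. The usual Leibniz rules hold \cite{Gig,Han}.
\item For $r\le1$ there is $\chi\in\D$, equal to $1$ on $B(p,r)$ and to $0$ outside $B(p,2r)$, with $r|\nabla\chi|+r^2|\Delta\chi|\lesssim1$ \cite{MN}.
\end{enumerate}

A vector field is \emph{regular} if it is a finite sum of fields $\psi\nabla x$ with $x\in\D$ and $\psi\in W^{1,2}\cap L^\infty$. For such $Z$ we have $\nabla Z\in L^2$, and the operator $D_Zu=2\ip{Z,\nabla u}+u\dv Z$ is skew-symmetric. Let $u,v$ be real finite combinations of eigenfunctions. Integration by parts gives Rellich's identity
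\begin{equation}\label{eq:rellich}
\int Hu\,\ip{Z,\nabla u}=\int\nabla Z(\nabla u,\nabla u)-\tfrac12\dv Z\,|\nabla u|^2 .
\end{equation}
Polarizing, with $\nabla^sZ$ the symmetric part of $\nabla Z$, we get
\begin{multline}\label{eq:comm}
\ip{Hv,D_Zu}-\ip{v,D_ZHu}\\=\int4\nabla^sZ(\nabla u,\nabla v)+\dv Z\cdot\big(vHu+uHv-2\ip{\nabla u,\nabla v}\big).
\end{multline}

\subsection{Harmonic coordinates}\label{subsec:harm}
Call $B(p,r)$ \emph{$\delta$-flat} if $r\le\delta$ and $B(p,200r)$ is $(1+\delta)$-bi-Lipschitz to an open subset of $\R^n$. For a harmonic map $x$ into $\R^n$ with $|\nabla x|\le C(n)$, set $G_{ab}=\ip{\nabla x_a,\nabla x_b}$. The \emph{error} of $x$ on a ball of radius $s$ is the average of $|G-I|+s^2|\Hess x|^2$ over this ball. We need two facts; see \cite{CC} and \cite[Section 3]{BNS}.
\begin{enumerate}
\item For any $\eps>0$ there is $\delta>0$ such that, if $B(p,r)$ is $\delta$-flat, then $B(p,100r)$ carries such a map with error at most $\eps$.
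\item If $s$ and the error of $x$ on $B(y,10s)$ are below a constant depending on $n$, then $|x(z)-x(y)|\ge d(y,z)-s/4$ on $B(y,s)$.
\end{enumerate}

\subsection{Spectral windows}\label{subsec:windows}
Let $u_j$ be a real orthonormal basis with $Hu_j=\la_j^2u_j$. On a double, choose each $u_j$ even or odd. For $\la\ge1$ set
\[L=\frac{H-\la^2}{2\la},\qquad s_j=\frac{\la_j^2-\la^2}{2\la}.\]
Let $V_W$ be the span of the $u_j$ with $|s_j|\le W$, and let $\Pi_W$ be the orthogonal projection onto $V_W$. Set
\[e(u)=|u|^2+\la^{-2}|\nabla u|^2,\qquad\bar e(u)=e(u)+\la^{-4}|Hu|^2.\]
The heat kernel bounds at time $\la^{-2}$ give
\begin{equation}\label{eq:trivial}
\bar e(u)\lesssim\la^n\|u\|^2\qquad(u\in V_\la).
\end{equation}
At almost every point, $\bar e$ is a sum of squares of $n+2$ linear functionals. So if $\bar e\le q$ on a subspace, for a positive definite quadratic form $q$, then $\sum_i\bar e(v_i)\le n+2$ for any $q$-orthonormal basis $v_i$. The same holds for $e$. We use this without further mention.

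\section{Decomposition in flat balls}\label{sec:dec}
\subsection{Good points}
Fix a sufficiently small $\eps>0$, and choose $\delta\le\eps$ as in Subsection \ref{subsec:harm}. For each dyadic $r\le1$ choose a maximal $r$-separated set. The balls of radius $r$ around its points will be called \emph{cells}. For each $\delta$-flat cell $B=B(p,r)$, fix a map $x$ as in Subsection \ref{subsec:harm}. Let $M$ be the maximal function of $|\Hess x|\cdot1_{B(p,100r)}$, and set
\[h_B=(r^{-1}+M)\cdot1_{B(p,4r)},\qquad\text{so that}\quad\int h_B^2\lesssim r^{n-2}.\]
A point $y\in B$ is \emph{good for $B$} if
\[s^2\fint_{B(y,s)}|\Hess x|^2\le(\eps s/r)^{1/2}\quad\text{for all }s\le50r.\]

\begin{lem}\label{lem:good}
At almost every good point, $|G-I|\le\frac14$. If $y$ is good and $s\le r$, then $|x-x(y)|\ge\frac12d(y,\cdot)$ on $B(y,r)$, and almost everywhere in $B(y,s)$ either $|G-I|\le\frac12$ or $h_B\gtrsim1/s$.
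\end{lem}

\begin{proof}
We have $|\nabla G|\lesssim|\Hess x|$. Summing the Poincar\'e inequality over dyadic balls around $y$ gives $\fint_{B(y,s)}|G-I|\lesssim\eps^{1/4}$ for all $s\le25r$. This proves the first claim. The second follows from Subsection \ref{subsec:harm}(2) with $s=2d(y,z)$. Summing around a Lebesgue point $z\in B(y,s)$ gives $|G(z)-I|\lesssim\eps^{1/4}+sM(z)$, which proves the third.
\end{proof}

\begin{prop}\label{prop:cover}
There is a family $\mathcal F$ of $\delta$-flat cells with $\sum_{\mathcal F}r^{n-3/2}<\infty$ such that almost every point is good for some cell of $\mathcal F$.
\end{prop}

\begin{proof}
By \cite[Proposition 7.4]{KLP}, almost all of $X$ is covered by balls $B(p_i,r_i)$ with $\sum r_i^{n-3/2}<\infty$, such that each $B(p_i,3r_i)$ has a $(1+\delta)$-bi-Lipschitz chart. Cover each of them by a bounded number of smaller $\delta$-flat cells. These cells form the first generation.

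Let $B(p,r)$ be a $\delta$-flat cell. By Vitali's lemma, its non-good points are covered by balls $B(y_i,5t_i)$, where the $B(y_i,t_i)$ are disjoint and violate the defining inequality. Thus
\[(\eps/r)^{1/2}\sum t_i^{n-3/2}\lesssim\int_{B(p,100r)}|\Hess x|^2\lesssim\eps r^{n-2}.\]
Since $\eps$ is small, the non-good points are covered by much smaller cells, necessarily $\delta$-flat, whose radii $r_i'$ satisfy $\sum(r_i')^{n-3/2}\le\frac12r^{n-3/2}$. These cells form the next generation. Let $\mathcal F$ be the union of all generations. The total volume of the $m$-th generation tends to $0$, and the claim follows.
\end{proof}

The family $\mathcal F$ has $\lesssim r^{3/2-n}$ cells of radius $r$. Their fourfold enlargements have bounded overlap. Denote their union by $O_r$, and the sum of the corresponding $h_B$ by $h_r$. Then $\vol O_r\lesssim r^{3/2}$ and $\int h_r^2\lesssim r^{-1/2}$. By H\"older's inequality $\|h_r\|_{5/4}\lesssim r^{1/5}$, so
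\begin{equation}\label{eq:h}
h=\sum_rh_r\in L^{5/4}(X).
\end{equation}

\subsection{Decomposition of the metric tensor}\label{subsec:frame}
For $B=B(p,r)\in\mathcal F$, multiply a cut-off function of $B$ by a smooth function of $G$ to obtain $\eta_B\colon X\to[0,1]$ with the following properties. It equals $1$ on $B\cap\{|G-I|\le\frac14\}$, vanishes outside $B(p,2r)\cap\{|G-I|\le\frac12\}$, and satisfies $|\nabla\eta_B|\lesssim h_B$. Order $\mathcal F$ by non-increasing radius and set
\[\zeta_B=\eta_B\prod_{B'<B}(1-\eta_{B'}).\]
By Lemma \ref{lem:good} and Proposition \ref{prop:cover}, $\sum\zeta_B=1$ almost everywhere.

For $\alpha=(B,a)$ with $1\le a\le n$, define
\[x_\alpha=\chi\cdot(x_a-x_a(p))\in\D,\qquad Y_\alpha=\zeta_B\sum_b(G^{-1})_{ab}\nabla x_b,\]
where $\chi$ is the cut-off function of $B(p,2r)$. The fields $Y_\alpha$ are regular. Let $I_r$ be the set of indices whose cell has radius $r$, and let $\zeta_r$ be the sum of the corresponding $\zeta_B$. For $\alpha\in I_r$, both $x_\alpha$ and $Y_\alpha$ vanish outside $O_r$. With sums over $I_r$, we have
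\begin{equation}\label{eq:frame}
\begin{gathered}
\sum Y_\alpha\otimes\nabla x_\alpha=\zeta_r\cdot g,\qquad\sum|Y_\alpha|\lesssim\zeta_r,\\
\sum\big(|\nabla x_\alpha|+r|\Delta x_\alpha|\big)\lesssim1,\qquad
\sum\int|\nabla Y_\alpha|^2+|\Hess x_\alpha|^2\lesssim r^{-1/2}.
\end{gathered}
\end{equation}
The last bound uses $|\nabla\zeta_B|\lesssim\sum_{r'\ge r}h_{r'}$.

\subsection{Concave functions}
A function $f$ is \emph{$1$-concave} if $f(\gamma(t))-t^2/2$ is concave along every unit speed geodesic $\gamma$.

\begin{lem}\label{lem:concave}
Let $f$ be Lipschitz and $1$-concave. There are regular fields $Z_m\to\nabla f$ in $L^1$ and functions $R_m\to0$ in $L^1$ such that $\nabla Z_m(\xi,\xi)\le1+R_m(y)$ for almost all $y$ and all unit vectors $\xi$ at $y$.
\end{lem}

\begin{proof}
Let $x\in\D$ and $w=\ip{\nabla f,\nabla x}$. For Lipschitz $\psi\ge0$ we claim that
\begin{equation}\label{eq:weakhess}
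-\int w\dv(\psi\nabla x)\le\int\psi\cdot\big(|\nabla x|^2+\Hess x(\nabla x,\nabla f)\big).
\end{equation}
We argue as in \cite[Section 7]{Ket}. With the measure $e^{kf}\vol$, $k>0$, the space $X$ is $\mathrm{RCD}(1-n-k,\infty)$ \cite{AGS}, and the Laplacian of $x$ becomes $\Delta x+kw$. The weak Bochner inequality with test function $\psi e^{-kf}$ reads
\begin{multline*}
\int-\tfrac12\ip{\nabla|\nabla x|^2,\nabla\psi-k\psi\nabla f}+(\Delta x+kw)\dv(\psi\nabla x)\\
\ge(1-n-k)\int\psi|\nabla x|^2 .
\end{multline*}
Dividing by $k\to\infty$ gives \eqref{eq:weakhess}.

Since $\Hess x\in L^2$ and $w\in L^\infty$, the commutator estimate \cite[Lemma 5.8]{AT} shows that $\dv(P_tw\cdot\nabla x)-P_t\dv(w\nabla x)\to0$ in $L^1$ as $t\to0$. Taking $\psi=p_t(y,\cdot)$ in \eqref{eq:weakhess}, we get
\begin{equation}\label{eq:moll}
\ip{\nabla x,\nabla P_tw}\le|\nabla x|^2+\Hess x(\nabla x,\nabla f)+o(1).
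\end{equation}
The term $o(1)$ tends to $0$ in $L^1$ and is a quadratic form in $x$. Hence, if $x$ ranges over a bounded subset of a finite-dimensional space, one error term serves for all $x$.

Fix $r_0>0$ and let $\theta=\sum_{r\ge r_0}\zeta_r$. Summing over $\alpha\in I_r$ with $r\ge r_0$, set $Z=\sum P_t(w_\alpha)Y_\alpha$, where $w_\alpha=\ip{\nabla f,\nabla x_\alpha}$. Then $Z\to\theta\nabla f$ in $L^1$ as $t\to0$. At a point where $\zeta_B\ne0$, write $\xi=\sum c_a\nabla x_{(B,a)}$. The $c_a$ are bounded, and $\ip{Y_{(B,a)},\xi}=\zeta_Bc_a$. Applying \eqref{eq:moll} to $\sum c_ax_{(B,a)}$ and summing over $B$ gives
\[\nabla Z(\xi,\xi)\le\theta+\sum\big(\ip{\nabla_\xi Y_\alpha,\xi}w_\alpha+\ip{Y_\alpha,\xi}\Hess x_\alpha(\xi,\nabla f)\big)+o(1).\]
Differentiating $\sum Y_\alpha\otimes\nabla x_\alpha=\theta g$ shows that the last sum equals $\ip{\nabla\theta,\xi}\ip{\xi,\nabla f}$. Finally, $|\nabla\theta|\lesssim h\cdot1_{\{\theta<1\}}\to0$ in $L^1$ as $r_0\to0$.
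\end{proof}

\section{Eigenfunctions in a narrow window}\label{sec:eig}
\subsection{An integral inequality}
\begin{lem}\label{lem:morawetz}
For any finite combination $u$ of eigenfunctions, any $y\in X$ and any $s\ge1/\la$,
\[\frac1s\int_{B(y,s)}e(u)\lesssim Q:=\int h\,e(u)+\|Lu\|\cdot\Big(\int e(u)\Big)^{1/2}.\]
\end{lem}

\begin{proof}
We may assume that $u$ is real and $s\ge A/\la$, for a large constant $A$ chosen below. We use two identities. The first follows from \eqref{eq:rellich}, and the second from integration by parts:
\begin{align}
\int\nabla Z(\nabla u,\nabla u)&=\tfrac12\int\dv Z\,(|\nabla u|^2-\la^2u^2)+2\la\int Lu\,\ip{Z,\nabla u},\label{eq:m1}\\
\int\psi\,(|\nabla u|^2-\la^2u^2)&=2\la\int\psi uLu-\int u\ip{\nabla\psi,\nabla u}.\label{eq:m2}
\end{align}

First let $y$ be good for a cell of $\mathcal F$ of radius $r\ge A/\la$. Let $\Theta$ be the supremum of $s^{-1}\int_{B(y,s)}e(u)$ over $A/\la\le s\le r$. We show that $\Theta\lesssim Q$. The radii $s\ge r/2$ contribute $\lesssim Q$, since $h\ge1/r$ on $B(y,r)$.

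For $s<r/2$, let $F(z)=(s^2+|z-x(y)|^2)^{1/2}$ on $\R^n$ and $Z=\chi\nabla(F\circ x)$, where $\chi$ is the cut-off function of $B(y,r/2)$. With $\partial_au=\ip{\nabla x_a,\nabla u}$ and $\psi=\chi\sum F_{ab}G_{ab}$, we have
\[\nabla Z(\nabla u,\nabla u)=\chi\sum F_{ab}\partial_au\,\partial_bu+O(h)|\nabla u|^2,\qquad\dv Z=\psi+O(h).\]
The Hessian $(F_{ab})$ is non-negative, and it is $\gtrsim1/s$ on $x(B(y,s))$. By Lemma \ref{lem:good}, with $d=d(y,\cdot)$,
\[|\psi|\lesssim\la,\qquad|\nabla\psi|\lesssim(s+d)^{-2}+\la h.\]
A dyadic decomposition gives $\int_{B(y,r)}e(u)(s+d)^{-2}\lesssim\Theta/s$. Insert \eqref{eq:m2} in \eqref{eq:m1}, use $|u||\nabla u|\le\la e(u)$, and divide by $\la^2$. This yields
\[\frac1{\la^2s}\int_{B(y,s)}\sum(\partial_au)^2\lesssim Q+\Theta/A.\]
By the last claim of Lemma \ref{lem:good}, we may replace $\sum(\partial_au)^2$ by $|\nabla u|^2$. Next apply \eqref{eq:m2} to the cut-off function of $B(y,s)$. Using the gradient bound on $B(y,2s)$, we get $s^{-1}\int_{B(y,s)}u^2\lesssim Q+\Theta/A$. Hence $\Theta\lesssim Q+\Theta/A$, and $\Theta\lesssim Q$ for large $A$.

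Now let $B(y,s)$ be arbitrary. If it contains a good point $y'$ of a cell of $\mathcal F$ of radius at least $2s$, apply the above to $B(y',2s)$. Otherwise $h\ge1/(2s)$ almost everywhere in $B(y,s)$, and the claim is immediate.
\end{proof}

\subsection{Good subspaces}
\begin{prop}\label{prop:good}
For $\la,S\ge1$ there is a subspace $V'_S\subset V_{\min\{S,\la\}}$ of codimension $\lesssim S^{-1/4}\la^{n-1}$ such that all $u\in V'_S$ satisfy
\begin{equation}\label{eq:good}
\bar e(u)\lesssim S\la^{n-1}\|u\|^2,\qquad\int_{B(y,s)}|u|^2\lesssim Ss\|u\|^2\quad(y\in X,\ s\ge1/\la).
\end{equation}
In particular, $\dim V_W\lesssim W\la^{n-1}$ for $1\le W\le\la$.
\end{prop}

\begin{proof}
For $S>\la$ take $V'_S=V_\la$ and use \eqref{eq:trivial}. For $S\le\la$, consider on $V_S$ the quadratic forms
\[b(u)=\int_{\{h>S\}}h\,e(u),\qquad q(u)=S\|u\|^2+b(u).\]
Then $Q\lesssim q(u)$ in Lemma \ref{lem:morawetz}. With $t=\la^{-2}$, the heat kernel bounds give $e(P_tu)\lesssim P_t(|u|^2)\lesssim\la^{n-1}q(u)$. The functions $u-\exp(1)P_tu$ and $u-\la^{-2}Hu$ have norm $\lesssim S\la^{-1}\|u\|$. Applying \eqref{eq:trivial} to them, we obtain
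\[\bar e(u)\lesssim\la^{n-1}q(u).\]
Let $v_i$ be an orthonormal basis of $V_S$ diagonalizing $b$, and let $b_i=b(v_i)$. Then $\sum e(v_i)/(S+b_i)\lesssim\la^{n-1}$. Multiply by $h$ and integrate over $\{h>S\}$. By \eqref{eq:h},
\[\sum_i\frac{b_i}{S+b_i}\lesssim S^{-1/4}\la^{n-1}.\]
The span of the $v_i$ with $b_i\le S$ has the required properties.
\end{proof}

\subsection{Commutators}
Let $Z$ be regular and $u\in V_\la$. From $\ip{v,D_Zu}=\int\ip{Z,v\nabla u-u\nabla v}$ and from \eqref{eq:comm} we get
\begin{equation}\label{eq:Dbounds}
\begin{aligned}
\|\Pi_\la D_Zu\|^2&\lesssim\la^2\int|Z|^2e(u),\\
\|(H+\la^2)^{-1}[H,D_Z]u\|^2&\lesssim\int|\nabla Z|^2\bar e(u).
\end{aligned}
\end{equation}
For a finite family $Z=(Z_\alpha)$ we regard $D_Z$ as vector-valued and set $|Z|^2=\sum|Z_\alpha|^2$. The same bounds then hold.

\begin{lem}\label{lem:jump}
Let $r\le1$, and let $Z$ be a finite family of regular fields with $|Z|\lesssim1$, $\int|Z|^2\lesssim r^{3/2}$ and $\int|\nabla Z|^2\lesssim r^{-1/2}$. Set $D_{jk}=\ip{u_k,D_Zu_j}$. Then, for $1\le W\le\la$,
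\begin{gather*}
\sum_{|s_j|,|s_k|\le W}\Big(\frac{1+|s_j-s_k|}W\Big)^2|D_{jk}|^2\lesssim\Big(\frac rW\Big)^{1/32}\la^{n+1},\\
\sum_{s_j\le\la/4,\ s_k>\la/2}|D_{jk}|^2\lesssim r^{-1/2}\la^n.
\end{gather*}
\end{lem}

\begin{proof}
Set $K=\Pi_WD_Z\Pi_W$. Then $\|K\|\lesssim\la$ and $\|[L,K]\|\lesssim W\la$. For $S\ge W$, use these bounds on the orthogonal complement of $V_W\cap V'_S$ in $V_W$. On $V_W\cap V'_S$ use \eqref{eq:good} and \eqref{eq:Dbounds}. For the Hilbert--Schmidt norms this gives
\begin{align*}
\|K\|_\HS^2&\lesssim\la^{n+1}(S^{-1/4}+Sr^{3/2}),\\
W^{-2}\|[L,K]\|_\HS^2&\lesssim\la^{n+1}(S^{-1/4}+SW^{-2}r^{-1/2}).
\end{align*}
Also $\|[L,K]\|_\HS\le2W\|K\|_\HS$, and $\min\{r^{3/2},W^{-2}r^{-1/2}\}\le r^{1/4}W^{-5/4}$. Taking $S=W(W/r)^{1/8}$ proves the first estimate.

In the second sum, $\la_k^2-\la_j^2\gtrsim\la_k^2+\la^2$. So the estimate follows from \eqref{eq:Dbounds} and \eqref{eq:trivial}.
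\end{proof}

\section{A sum rule}\label{sec:sum}
\subsection{The identity}
Let $\sigma$ be either $\id$ or $\iota$. Write $\sigma u_j=\sigma_ju_j$ with $\sigma_j=\pm1$. For a bounded function $\psi$ set
\[N_\sigma(\la)=\sum_{\la_j\le\la}\sigma_j,\qquad R_\sigma[\psi](\la)=\sum_j\sigma_j(\la^2-\la_j^2)_+\int\psi u_j^2.\]
Let $x_\alpha^\pm$ and $Y_\alpha^\pm$ be the even and odd parts of $x_\alpha$ and $Y_\alpha$ under $\sigma$. Omitting $\alpha$, set
\[B^\pm_{jk}=\ip{u_k,D_{\nabla x^\pm}u_j},\qquad C^\pm_{jk}=\ip{u_k,D_{Y^\pm}u_j}.\]
For $s\le0<s'$ let $\kappa^+(s,s')=\frac s{s-s'}-\frac12$ and $\kappa^-(s,s')=-\frac12$. Elsewhere let $\kappa^\pm=0$. Define
\begin{equation}\label{eq:Xi}
\Xi_\sigma(\la)=\la^{-n-1}\sum_{r\ge1/\la}\ \sum_{\alpha\in I_r}\ \sum_\pm\ \sum_{j,k}\sigma_j\,\kappa^\pm(s_j,s_k)\,C^\pm_{jk}B^\pm_{jk}.
\end{equation}
Here $|s_j-s_k|\ge\max\{|s_j|,|s_k|\}$ in every non-zero term. Apply Lemma \ref{lem:jump} to dyadic windows, together with the Cauchy--Schwarz inequality. We see that the terms with a given $r$ and with $s_k-s_j\ge W\ge0$ have total absolute value
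\begin{equation}\label{eq:tail}
\lesssim\Big(\frac r{1+W}\Big)^{1/32}+\frac1{\la\sqrt r}.
\end{equation}
In particular, $\Xi_\sigma$ is bounded.

\begin{prop}\label{prop:sum}
There is a bounded function $\vartheta$, equal to $n$ if $\sigma=\id$, such that
\[2\la^2N_\sigma(\la)=R_\sigma[\vartheta+2](\la)-\la^{n+1}\Xi_\sigma(\la)+o(\la^{n+1}).\]
\end{prop}

\begin{proof}
Consider first an even pair $x=x_\alpha^+$, $Y=Y_\alpha^+$, and let $x_{jk}=\int xu_ju_k$. Since $H(xu_j)=\la_j^2xu_j-D_{\nabla x}u_j$, we have $B^+_{jk}=(\la_j^2-\la_k^2)x_{jk}$. Parseval's identity gives
\[\int\ip{Y,\nabla x}u_j^2=-\ip{xu_j,D_Yu_j}=-\sum_kC^+_{jk}x_{jk}.\]
Multiply by $\sigma_j(\la^2-\la_j^2)_+$ and sum over $j$. The matrix $\sigma_jC^+_{jk}x_{jk}$ is antisymmetric. So the terms with $\la_k\le\la$ add up to the sum of $\frac12\sigma_jC^+_{jk}B^+_{jk}$ over the same pairs. A term with $\la_j\le\la<\la_k$ equals $\sigma_j(\kappa^++\frac12)C^+_{jk}B^+_{jk}$. Thus
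\[R_\sigma[\ip{Y^+,\nabla x^+}]=\frac12\sum_{\la_j\le\la}\sigma_j\ip{D_{Y^+}u_j,D_{\nabla x^+}u_j}+\sum_{j,k}\sigma_j\kappa^+C^+_{jk}B^+_{jk}.\]
For an odd pair, the matrix $\sigma_jC^-_{jk}B^-_{jk}$ is antisymmetric, so
\[0=\frac12\sum_{\la_j\le\la}\sigma_j\ip{D_{Y^-}u_j,D_{\nabla x^-}u_j}+\sum_{j,k}\sigma_j\kappa^-C^-_{jk}B^-_{jk}.\]
Add these identities. By parity, the two inner products add up to $\ip{D_{Y_\alpha}u_j,D_{\nabla x_\alpha}u_j}$, which equals
\[\int4\ip{Y_\alpha,\nabla u_j}\ip{\nabla x_\alpha,\nabla u_j}+\ip{J_\alpha,\nabla(u_j^2)}+\dv Y_\alpha\,\Delta x_\alpha\,u_j^2,\]
where $J_\alpha=\dv Y_\alpha\cdot\nabla x_\alpha+\Delta x_\alpha\cdot Y_\alpha$. We multiply the three terms by $\sigma_j$ and sum over $\la_j\le\la$ and $\alpha\in I_r$, $r\ge1/\la$, using \eqref{eq:trivial} and \eqref{eq:frame}.

Since $\sum_{r<1/\la}\int\zeta_r\lesssim\la^{-3/2}$, the first term gives
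\[4\sum_{\la_j\le\la}\sigma_j\la_j^2+O(\la^{n+1/2})=4\big(\la^2N_\sigma-R_\sigma[1]\big)+O(\la^{n+1/2}).\]
The third term gives $O(\la^{n+1/2})$. For the second term, note that $\sum_{I_r}\|J_\alpha\|_1\lesssim r^{1/2}$. The fields $\la^{-n-1}\nabla\sum_{\la_j\le\la}\sigma_ju_j^2$ are bounded. They tend weakly to $0$, as one sees by integrating by parts against regular fields. So the second term gives $o(\la^{n+1})$.

Finally, $\vartheta=\sum_\alpha\ip{Y_\alpha^+,\nabla x_\alpha^+}$ is bounded by \eqref{eq:frame}. Omitting its terms with $r<1/\la$ changes $R_\sigma[\vartheta]$ by $O(\la^{n+1/2})$.
\end{proof}

\subsection{The boundary}
Call $f$ \emph{slowly oscillating} if $f(\la')-f(\la)\to0$ whenever $\la\to\infty$ and $\la'/\la\to1$.

\begin{lem}\label{lem:slow}
For bounded $\psi$, the function $\la^{-n-1}R_\iota[\psi]$ is bounded for $\la\ge1$ and slowly oscillating.
\end{lem}

\begin{proof}
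Let $W\ge1$, and let $F$ be even and rapidly decreasing, with $\supp\hat F\subset[-1/W,1/W]$. The sum $\sum\sigma_jF(\la_j)u_j(y)^2$ is the kernel of $F(\sqrt H)$ at $(y,\iota y)$. By finite propagation speed it vanishes outside $B(\partial,1/W)$, a set of volume $\lesssim1/W$. Apply Proposition \ref{prop:good} with $S=W$ at the frequencies $mW$. We obtain
\begin{equation}\label{eq:twist}
\Big|\sum_j\sigma_jF(\la_j)\int\psi u_j^2\Big|\lesssim\sum_{m\ge1}(mW)^{n-1}\sup_{[(m-1)W,mW]}|F|.
\end{equation}
For $W=1$ no condition on $\hat F$ is needed.

Let $f_\la(\mu)=(\la^2-\mu^2)_+$. Fix an even Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals $1$ near $0$. Let $f_{\la,W}$ be the corresponding mollification of $f_\la$ at scale $W\le\la$. Mollification preserves polynomials, so
\[|f_\la-f_{\la,W}|(\mu)\lesssim\la W\big(1+|\mu-\la|/W\big)^{-n-2}\qquad(\mu\ge0).\]
Apply \eqref{eq:twist} to $f_\la-f_{\la,1}$ and to consecutive dyadic differences. It follows that, for dyadic $W$, replacing $f_\la$ by $f_{\la,W}$ changes $R_\iota[\psi]$ by $O(W\la^n)$. For $W$ comparable to $\la$, the estimate \eqref{eq:twist} applied to $f_{\la,W}$ gives boundedness.

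Let $\la\le\la'\le(1+\eps^2)\la$, and take $W$ comparable to $\eps\la$. Then $|f_{\la',W}-f_{\la,W}|\lesssim\eps^2\la^2(1+\mu/\la)^{-n-2}$. By \eqref{eq:twist}, $R_\iota[\psi](\la')-R_\iota[\psi](\la)=O(\eps\la^{n+1})$.
\end{proof}

\begin{lem}\label{lem:heat}
As $t\to0$, we have $(4\pi t)^{(n-1)/2}\Tr(\iota P_t)\to\frac12\mathcal H^{n-1}(\partial)$.
\end{lem}

\begin{proof}
The left side is the mass of $m_t=(4\pi t)^{(n-1)/2}p_t(y,\iota y)\cdot\vol$. By \eqref{eq:strip} and the Gaussian bound, the mass outside $B(\partial,A\sqrt t)$ is uniformly small for large $A$, and any limit $m$ of the $m_t$ satisfies $m\lesssim\mathcal H^{n-1}|_\partial$.

Consider an almost isometric equivariant chart as in Subsection \ref{subsec:alex}. By the continuity of heat kernels, $(4\pi t)^{n/2}p_t(y,\iota y)$ is close to $e^{-d(y,\partial)^2/t}$ on compact parts of this chart, for small $t$ and $d(y,\partial)\le A\sqrt t$. Since $\int_\R e^{-s^2/t}ds=\frac12\sqrt{4\pi t}$, the density of $m$ is $\frac12$ almost everywhere.
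\end{proof}

\section{Wave group and geodesic flow}\label{sec:flow}
\subsection{The limit space}
Fix a sequence $\la\to\infty$ and a free ultrafilter on it; limits are taken along the ultrafilter. From now on functions are complex-valued. Constants may depend on any data that are fixed independently of $\la$.

Let $\K$ be the ultraproduct of the spaces of Hilbert--Schmidt operators on $L^2(X)$, with the norms $\la^{(1-n)/2}\|\cdot\|_\HS$. A sequence of operators is \emph{bounded} if the operator norms are bounded. Such sequences act on $\K$ by left multiplication. Let $\K_W$ consist of the vectors $\Pi_Wm$ with $m$ bounded, and let $\HH$ be the closure of $\bigcup_W\K_W$.

The operators $U_t=e^{-itL}$ form a strongly continuous unitary group on $\HH$. Its generator, still denoted by $L$, is bounded on each $\K_W$, and $\bigcup\K_W$ is a core.

Call $v\in\K_W$ \emph{tame} if it has a bounded representative such that, for all $w\in L^2(X)$ and $s\ge1/\la$,
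\[\bar e(vw)\lesssim\la^{n-1}\|w\|^2,\qquad\int_{B(y,s)}|vw|^2\lesssim s\|w\|^2.\]
Then the \emph{density} $\la^{1-n}\sum_j\bar e(vu_j)$ of $v$ is bounded.

\begin{lem}\label{lem:tame}
The vectors $v$ for which all $U_tv$ are tame, uniformly for bounded $t$, are dense in $\K_W$.
\end{lem}

\begin{proof}
For $S\ge W$, let $\Gamma$ be the orthogonal projection onto
\[\{u\in V_W:\ L^ku\in V'_{2^kS}\text{ for all }k\ge0\}.\]
This subspace has codimension $\lesssim S^{-1/4}\la^{n-1}$ in $V_W$. Hence $\Gamma m\to\Pi_Wm$ as $S\to\infty$, for any bounded $m$. Expanding $U_t$ in its power series and applying \eqref{eq:good} to each term shows that $U_t\Gamma m$ is tame.
\end{proof}

\subsection{Symbols}
For $a\in C_c^\infty(\Omega\times\R^n)$ let $\Op(a)=a(y,-i\nabla/\la)$. We identify vectors and covectors by $g$, and write $p_Z(\xi)=\ip{Z,\xi}$.

\begin{prop}\label{prop:symbols}
There is a projection-valued measure $E$ on $\Sigma X$, acting on $\HH$, with the following properties. Write $av=\int a\,dE\,v$ and $\nu_v=\|E(\cdot)v\|^2$.
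\begin{enumerate}
\item Each $\nu_v$ is absolutely continuous with respect to $\M$, with bounded density if $v$ is tame.
\item The sequences $\Op(a)$ and $b\in L^\infty(X)$ act as $a$ and $b$.
\item $\la^{-1}\nabla v=i\xi v$ for $v\in\K_W$.
\item For regular $Z$, the bounded sequence $\Pi_\la D_Z\Pi_\la/(2i\la)$ acts as $p_Z$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} First use the Lebesgue measure on $\Omega$, which gives an equivalent norm on $\K$. By the semiclassical calculus \cite[Chapters 4 and 5]{Zw}, $\Op$ extends to a $*$-representation of $C_0(\Omega\times\R^n)$ on $\K$. Let $E$ be its spectral measure, and let $\HH'$ be the closed span of the vectors $\Op(a)v$ with $v$ tame.

Let $v$ be tame. Its density is bounded and $\|\nabla v\|\lesssim\la$, so no mass escapes to $\partial\Omega$ or to infinity. Hence $v\in\HH'$, and $\HH\subset\HH'$. The kernel of $\Op(a)$ is uniformly integrable in each variable, so $\|b\Op(a)v\|\lesssim\|b\|_2$ for any bounded function $b$. Approximating $b$ by smooth functions, we see that it acts on $\HH'$ as the symbol $b(y)$. This applies to $\sqrt{\det g}$. Hence $E$ is orthogonal on $\HH'$ for the original norm too, and we return to that norm.

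\emph{Step 2.} Both $\Op(a)\la^{-1}\partial_lv$ and $\la^{-1}\partial_l\Op(a)v$ equal $i\xi_lav$. Testing the equation $Hv=\la^2v+O(\la)$ with $\Op(a)v$ therefore gives $\int a\cdot(|\xi|^2-1)\,d\nu_v=0$. Thus $\nu_v$ is concentrated on $\Sigma X$. Since $\|\la^{-1}\nabla v\|=\|v\|$, expanding the square shows that $\|\la^{-1}\nabla v-i\xi v\|=0$. By density, (3) follows.

\emph{Step 3.} Choose $w\in C_c^\infty(\R^n)$ with $|\hat w|\ge1$ on the unit ball. For $0<\theta\le1$ and $\xi_0\in\R^n$ set
\[\psi_z(y)=(\theta\la)^{n/2}w(\theta\la(y-z))e^{i\la\xi_0\cdot y}.\]
Let $0\le b\in C_c^\infty(\Omega)$. On $L^2(\Omega,dy)$, the operator $(\theta\la)^n\int b(z)\ip{\psi_z,\cdot}\psi_z\,dz$ differs from $\Op\big(b\cdot|\hat w((\xi-\xi_0)/\theta)|^2\big)$ by $o(1)$ in norm. The function $\psi_z$ is supported in a ball of radius $\lesssim1/(\theta\la)$, so tameness gives $\|v^*\psi_z\|^2\lesssim1/(\theta\la)$. Therefore, uniformly in $b$, $\theta$ and $\xi_0$,
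\[\int_{\{|\xi-\xi_0|\le\theta\}}b\,d\nu_v\lesssim\theta^{n-1}\int b.\]
Together with Step 2 this gives $\nu_v\lesssim\M$, and (1) follows.

\emph{Step 4.} It remains to prove $\HH'=\HH$. For tame $v$ we have $D_Zv/(2i\la)=p_Zv$, by (3) and since $\dv Z\in L^2$. Write
\[(H-\la^2)D_Zv=[H,D_Z]v+2\la D_ZLv.\]
By \eqref{eq:Dbounds} and the skew-symmetric form of $D_Z$, the vector $(H+\la^2)^{-1}(H-\la^2)D_Zv$ has bounded norm. Hence $\|(1-\Pi_{W'})p_Zv\|\lesssim1/W'$, and so $p_Zv\in\HH$. Likewise, for $b\in\D$ the vector $Lbv$ has bounded norm, so $bv\in\HH$. The real functions $b$ and $p_Z$ generate $L^\infty(\Sigma X)$ as a von Neumann algebra. Thus $\HH$ is invariant under $E$, and (4) holds.
\end{proof}

By (2) and (4), $\sigma E(A)=E(\sigma A)\sigma$ for every Borel set $A$.

\subsection{Propagation}
\begin{thm}\label{thm:egorov}
For all Borel sets $A\subset\Sigma X$ and all $t$, we have $U_tE(A)=E(\phi_tA)U_t$ on $\HH$.
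\end{thm}

\begin{proof}
\emph{Step 1: the Liouville equation.} For real $b\in\D$ and regular $Z$, set $\dot b=p_{\nabla b}$ and $\dot p_Z=\nabla Z(\xi,\xi)$. Let $a$ be $b$ or $p_Z$. For tame $w$ and $v\in\bigcup\K_W$ we have
\begin{equation}\label{eq:ehrenfest}
i\ip{Lv,aw}-i\ip{v,aLw}=\ip{v,\dot aw},
\end{equation}
the inner product being linear in the second argument. For $a=b$ this follows from $[H,b]=-D_{\nabla b}$. For $a=p_Z$, divide \eqref{eq:comm} by $4\la^2$ and use Proposition \ref{prop:symbols}(3); the terms with $\dv Z$ cancel in the limit. The coefficients are only in $L^2$, but they can be truncated because $w$ has bounded density.

Let $\mathcal E$ be the set of $v$ in the domain of $L$ with $\nu_v\lesssim\M$. The identity \eqref{eq:ehrenfest} extends to $v\in\mathcal E$, and then its right side equals $\ip{\dot av,w}$. In this form it extends, by Lemma \ref{lem:tame}, to all $w\in\bigcup\K_W$. Therefore $av\in\mathcal E$ and $iL(av)=ia\,Lv+\dot av$. By induction the same holds for polynomials $a$ in such functions, with $\dot a$ given by the Leibniz rule.

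Let $v$ be as in Lemma \ref{lem:tame}, and set $\nu_t=\nu_{U_tv}$. Then $\nu_t\lesssim\M$ for bounded $t$, and
\begin{equation}\label{eq:liouville}
\frac d{dt}\int a\,d\nu_t=\int\dot a\,d\nu_t.
\end{equation}

\emph{Step 2: superposition.} For $q\in X$ and $0<c\le\frac14$ consider
\[f_{q,c}=\tfrac12\big(\min\{d(q,\cdot),2c\}-c\big)_+^2.\]
Since $(d-c)\coth d<1$ for $c\le d\le2c$, comparison shows that $f_{q,c}$ is $1$-concave. Let $q$ range over a countable dense set and $c$ over the rationals. Form a countable list consisting of
\begin{itemize}
\item $1$-Lipschitz functions $b_i\in\D$ that determine the distance and whose gradients span almost all tangent spaces, together with the $p_{\nabla b_i}$;
\item the functions $P_{1/m}f_{q,c}$;
\item the $p_{Z_m}$, where the $Z_m$ are given by Lemma \ref{lem:concave} for $f_{q,c}$.
\end{itemize}
The $b_i$ are obtained by applying the heat flow to distance functions and normalizing. Outside a null set, the list embeds $\Sigma X$ into $\R^\infty$, and \eqref{eq:liouville} becomes a continuity equation there.

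By the superposition principle \cite[Theorem 7.1]{AT}, on any bounded time interval there is a measure on curves $t\mapsto\xi_t$ with marginals $\nu_t$ and the following property. Along almost every curve, each function $a$ of the list is absolutely continuous with derivative $\dot a$.

The functions $b_i$ show that the footpoints $y_t$ form a $1$-Lipschitz curve. Since $\nu_t\lesssim\M$, we may let $m\to\infty$. We find that, for almost every curve, $f_{q,c}(y_t)$ has derivative $\ip{\nabla f_{q,c},\xi_t}$ almost everywhere, and that $f_{q,c}(y_t)-t^2/2$ is concave. By continuity, the concavity holds for all $q$.

\emph{Step 3: the curves are geodesics.} For almost every curve and almost every $s$, the vector $\xi_s$ is tangent to a complete geodesic $\gamma$ with $\gamma(0)=y_s$, and all the derivative formulas above hold at $s$. Choose a small rational $\ell$ such that $\gamma$ minimizes on $[0,2\ell]$. Set $q=\gamma(\ell)$ and $c=2\ell/3$. If points of the dense set converge to $q$, then the directions from $y_s$ to them converge to $\xi_s$. Concavity therefore gives
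\[f_{q,c}(y_{s+t})\le\tfrac12(\ell-c-t)^2.\]
Thus $d(q,y_{s+\ell-c})\le c$. The curve $y$ is $1$-Lipschitz and the shortest path from $y_s$ to $q$ is unique, so $y_{s+t}=\gamma(t)$ for $0\le t\le\ell-c$. At the end of any interval on which the two curves agree, the same argument applies with the left derivative. Hence they agree for all $t\ge0$.

Comparing the derivatives of the $b_i$ gives $\xi_{s+t}=\phi_t\xi_s$ for almost all $t\ge0$. Thus $\nu_{s+t}=(\phi_t)_*\nu_s$ for almost all $s$ and $t\ge0$. Both sides are continuous in total variation, so this holds for all $s,t$. By density, $\nu_{U_tv}=(\phi_t)_*\nu_v$ for all $v\in\HH$. Apply this to $E(A)v$ and $v-E(A)v$ to finish the proof.
\end{proof}

\section{Traces}\label{sec:trace}
\subsection{Vanishing of traces}
Write $\tau(K)=\lim\la^{1-n}\Tr K$. By Proposition \ref{prop:good}, the limit of the measures $\la^{1-n}\sum\delta_{s_j}$ is \emph{translation bounded}, that is, uniformly bounded on unit intervals. For a continuous rapidly decreasing $f$, the sequence $f(L)$ defines a vector of $\HH$. Factor $f=f_1f_2$ into two such functions. If $m,m'$ are bounded sequences preserving $\HH$, then
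\begin{equation}\label{eq:tau}
\tau(mf(L)m')=\ip{(f_2(L)m')^*,mf_1(L)}=\lim_{W\to\infty}\ip{\Pi_W,mf(L)m'\Pi_W}.
\end{equation}
The second equality holds because $\Pi_W\to1$ strongly on $\HH$.

Each $E(A)$ is induced by a bounded sequence. Indeed, it is a strong limit of uniformly bounded sequences $\Op(a)$. A diagonal sequence agrees with $E(A)$ on the countably many vectors $\Pi_W$, $W\in\mathbb N$. It then agrees with $E(A)$ on all of $\HH$, since both commute with right multiplications. By \eqref{eq:tau}, the traces below are well defined and countably additive in $A$.

\begin{lem}\label{lem:vanish}
Let $f,\tilde f$ be Schwartz functions with compactly supported Fourier transforms; we also allow $\tilde f=1$. Let $I$ be the sum of the two supports. Let $C,B$ be bounded sequences acting on $\HH$ as functions on $\Sigma X$. Suppose that, for almost every $\xi\in A$, we have $\sigma\phi_t\xi\ne\xi$ for all $t\in I\cup-I$. Then
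\[\tau\big(E(A)\,\sigma f(L)\,C\,\tilde f(L)\,B\big)=0.\]
\end{lem}

\begin{proof}
For almost every $\xi\in A$, the uniform distance on $[0,1]$ between $\gamma_\xi$ and $\sigma\gamma_\xi(t+\cdot)$ has a positive minimum over $t\in I\cup-I$. The space of curves is separable. So, by countable additivity, we may assume that $\sigma\phi_tA\cap A=\varnothing$ for all such $t$.

Set $K=\sigma f(L)C\tilde f(L)B$. Fourier inversion and Theorem \ref{thm:egorov} give $E(A)KE(A)=0$ on $\HH$. By cyclicity of the trace and \eqref{eq:tau},
\[\tau(E(A)K)=\tau(E(A)^2K)=\tau(E(A)KE(A))=0.\qedhere\]
\end{proof}

\subsection{The density of states}
\begin{prop}\label{prop:density}
Let $T>T'$ on $A$, and let $f$ be a Schwartz function with $\supp\hat f\subset(-T',T')$. Then
\[\tau(E(A)f(L))=\frac{\M(A)}{(2\pi)^n}\int f,\qquad\tau(E(A)\,\iota f(L))=0.\]
\end{prop}

\begin{proof}
The second equality is a case of Lemma \ref{lem:vanish}. The functional $f\mapsto\tau(E(A)f(L))$ is a translation bounded measure. By Lemma \ref{lem:vanish}, its Fourier transform vanishes for $0<|t|<T'$. A bounded function with spectrum $\{0\}$ is constant. Hence $\tau(E(A)f(L))=\mathcal N(A)\int f$ for some number $\mathcal N(A)$. Taking $T'=T_0$, we see that $\mathcal N$ is an absolutely continuous measure on $\Sigma X$. We must show that $\mathcal N=(2\pi)^{-n}\M$.

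Fix $a\in C_c^\infty(\Omega\times\R^n)$ and $x\in\D$, and set $D=D_{\nabla x}$. Fix $\chi\in C_c^\infty(-1,1)$ with integral $1$, and let $\chi_W=W^{-1}\chi(\cdot/W)$. Define
\[\Phi_\la(W)=\la^{1-n}\Tr\Big(\Op(a)\frac D{2i\la}\chi_W(L)\Big).\]
For large $W$, convolving $\chi_W$ with a fixed Schwartz function of integral $1$ changes the limiting trace by $O(1/W)$. Hence
\begin{equation}\label{eq:small}
\lim_{W\to\infty}\lim_\la\Phi_\la(W)=\int a\,p_{\nabla x}\,d\mathcal N.
\end{equation}

\emph{Intermediate windows.} Let $1\le W\le\la/8$, and let $F$ be the compactly supported primitive of $\chi_W-\chi_{2W}$. By Schur's test $\|[\Op(a),x]\|\lesssim1/\la$. Therefore
\[\Tr(\Op(a)[x,F(L)])=\Tr([\Op(a),x]F(L))=O(W\la^{n-2}).\]
The operator $K=[x,F(L)]-DF'(L)/(2\la)$ has the entries
\[\ip{u_k,Ku_j}=\Big(\frac{F(s_j)-F(s_k)}{s_j-s_k}-F'(s_j)\Big)\frac{D_{jk}}{2\la}.\]
The bracket is $\lesssim W^{-1}\min\{1,|s_j-s_k|/W\}$. It vanishes unless $|s_j|\le2W$ or $|s_k|\le2W$, so $K$ has rank $\lesssim W\la^{n-1}$. Lemma \ref{lem:jump} with $r=1$, summed over dyadic windows, gives $\|K\|_\HS^2\lesssim W^{-2}\la^{n-1}$. So the trace norm of $K$ is $\lesssim W^{-1/2}\la^{n-1}$, and
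\begin{equation}\label{eq:middle}
|\Phi_\la(W)-\Phi_\la(2W)|\lesssim W^{-1/2}+W/\la.
\end{equation}

\emph{Wide windows.} Let $v$ be the spectral projection of $H$ for $[0,c\la^2]$. Step 1 of the proof of Proposition \ref{prop:symbols} applies to $v$ with the norm $\la^{-n/2}\|\cdot\|_\HS$. It gives a measure $\nu$ on $\Omega\times\R^n$. Since $\|\Op(a)v\|_\HS\le\|\Op(a)\|_\HS$, we have $\nu\le(2\pi)^{-n}dy\,d\xi$.

Let $\nu_0$ be the restriction of $(2\pi)^{-n}dy\,d\xi$ to $\{|\xi|^2\le c\}$. By the leading term in Weyl's law, $\nu$ and $\nu_0$ have the same mass, and
\[\int|\xi|^2d\nu\le\|\la^{-1}\nabla v\|^2=\int|\xi|^2d\nu_0.\]
This forces $\nu=\nu_0$ and, as before, $\la^{-1}\nabla v=i\xi v$. Integrating over $c$, we obtain
\[\lim_\la\Phi_\la(\eps\la)=(2\pi)^{-n}\int a\,p_{\nabla x}\,\chi_\eps\Big(\frac{|\xi|^2-1}2\Big)dy\,d\xi.\]
As $\eps\to0$, this tends to $(2\pi)^{-n}\int a\,p_{\nabla x}\,d\M$.

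The sum of \eqref{eq:middle} over dyadic windows between $W$ and $\eps\la$ is $O(W^{-1/2}+\eps)$. Comparing with \eqref{eq:small} gives $p_{\nabla x}\cdot\mathcal N=(2\pi)^{-n}p_{\nabla x}\cdot\M$. This holds for all $x\in\D$, and the claim follows.
\end{proof}

\subsection{The averaged asymptotics}
Fix an even real Schwartz function $\rho$ with $\int\rho=1$ and $\supp\hat\rho\subset(-T_0,T_0)$. Extend $\Xi_\sigma$ by zero to $\la<1$, and the counting functions by zero to $\la<0$.

\begin{lem}\label{lem:average}
$(\rho*\Xi_\sigma)(\la)\to0$ as $\la\to\infty$.
\end{lem}

\begin{proof}
It suffices to show that the limit along the ultrafilter is zero. By \eqref{eq:tail}, we may fix $\alpha$ and the sign in \eqref{eq:Xi}, and insert a factor $\chi(s_k-s_j)$ with $\chi\in C_c(\R)$. Let $m$ be the limit of the measures
\[\la^{-n-1}\sum_{|s_j|,|s_k|\le\la}\sigma_jC^\pm_{jk}B^\pm_{jk}\,\delta_{(s_j,s_k)}.\]
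By Proposition \ref{prop:good}, $m$ is a translation bounded measure on $\R^2$. Let $\bar m$ be its average over the translations by $(u,u)$, with weight $\rho(u)\,du$. The corresponding average of the function $\kappa^\pm(s,s')\chi(s'-s)$ is continuous and rapidly decreasing. So the limit in question is $\int\kappa^\pm(s,s')\chi(s'-s)\,d\bar m$.

We have $m(f\otimes\tilde f)=4\tau(\sigma f(L)C\tilde f(L)B)$, where $C$ and $B$ are the sequences of Proposition \ref{prop:symbols}(4) for $Y^\pm$ and $\nabla x^\pm$. Apply Lemma \ref{lem:vanish} with $A=\Sigma X$.

If $\sigma=\iota$, then $\hat m$ vanishes for $|t+t'|<T_0$, and $\bar m=0$. If $\sigma=\id$, only the sign $+$ occurs, and the Fourier transform of $\bar m$ is supported on the line $t+t'=0$. Being translation bounded, $\bar m$ is then invariant under diagonal translations. But $\kappa^+$ has integral zero along every line parallel to the diagonal.
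\end{proof}

\begin{prop}\label{prop:averaged}
As $\la\to\infty$,
\begin{align*}
\rho*N&=c_n\vol X\cdot\la^n+o(\la^{n-1}),\\
\rho*N_\iota&=\tfrac12c_{n-1}\mathcal H^{n-1}(\partial)\cdot\la^{n-1}+o(\la^{n-1}).
\end{align*}
\end{prop}

\begin{proof}
Let $R=R_\id[1]$, so that $R'=2\la N$. Proposition \ref{prop:sum} gives $(\la^{-n-2}R)'=O(\la^{-2})$. Integrating to infinity and substituting back, we find that $\beta_\id=\la^{1-n}(N-c_n\vol X\cdot\la^n)$ is bounded for $\la\ge1$. Set $\beta_\iota=\la^{1-n}N_\iota$. Then Proposition \ref{prop:sum} becomes
\[\beta_\sigma=\bar\beta_\sigma-\tfrac12\Xi_\sigma+o(1),\]
where
\[\bar\beta_\id(\la)=\frac{n+2}{\la^{n+1}}\int_0^\la\mu^n\beta_\id(\mu)\,d\mu,\qquad\bar\beta_\iota(\la)=\frac{R_\iota[\vartheta+2](\la)}{2\la^{n+1}}.\]
Both functions $\bar\beta_\sigma$ are bounded and slowly oscillating; for the second this is Lemma \ref{lem:slow}.

Given $\la_m\to\infty$, pass to a subsequence such that $\bar\beta_\sigma(\la_m\mu)$ converges, locally uniformly in $\mu>0$, to a bounded continuous function $\beta$. By Lemma \ref{lem:average}, the functions $\beta_\sigma(\la_m\mu)$ converge weakly to $\beta$.

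If $\sigma=\id$, then $\mu^{n+1}\beta(\mu)=(n+2)\int_0^\mu t^n\beta(t)\,dt$. So $\beta$ is a multiple of $\mu$, and boundedness gives $\beta=0$. If $\sigma=\iota$, Lemma \ref{lem:heat} gives, for all $t>0$,
\[\int_0^\infty2t\mu^ne^{-t\mu^2}\beta(\mu)\,d\mu=\tfrac12\mathcal H^{n-1}(\partial)(4\pi t)^{-(n-1)/2}.\]
By uniqueness of the Laplace transform, $\beta=\frac12c_{n-1}\mathcal H^{n-1}(\partial)$.

Thus $\bar\beta_\sigma$ converges to the respective constant. Convolving with $\rho$ and using Lemma \ref{lem:average} again finishes the proof.
\end{proof}

\subsection{Final step}
\begin{proof}[Proof of Theorem \ref{thmmain}]
The right side is finite because $T>T_0$. If the original space has no boundary, set $\mathsf p=1$ and $\theta=1$. Otherwise set $\mathsf p=\frac12(1\pm\iota)$ and $\theta=\frac12$, so that $N^\pm=\frac12(N\pm N_\iota)$. By Proposition \ref{prop:averaged}, $\rho*N^\pm$ has the required two-term expansion. It remains to prove that, along any sequence and ultrafilter,
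\begin{equation}\label{eq:goal}
\big|\lim\la^{1-n}(N^\pm-\rho*N^\pm)\big|\le\frac\theta{(2\pi)^n}\int_{\Sigma X}\frac\pi T\,d\M.
\end{equation}

Choose $T_0<T_1<\dots<T_k$. Set $A_i=\{T_i<T\le T_{i+1}\}$ for $i<k$, and $A_k=\{T>T_k\}$. These sets are $\iota$-invariant, so each $E(A_i)\mathsf p$ is a projection. By \eqref{eq:tau}, the functionals
\[\mu_i(f)=\tau(E(A_i)\,\mathsf pf(L))\]
are positive, translation bounded measures. Put $\Theta(s)=\int_s^\infty\rho$. The limit in \eqref{eq:goal} lies between $\sum\mu_i(1_{(-\infty,0)}-\Theta)$ and $\sum\mu_i(1_{(-\infty,0]}-\Theta)$.

Let $T'<T_i$ be close to $T_i$. Beurling's extremal functions \cite{Vaa} provide $\Theta^-\le1_{(-\infty,0)}$ and $\Theta^+\ge1_{(-\infty,0]}$ with spectrum in $[-T',T']$. They satisfy $\Theta^\pm-\Theta=O(s^{-2})$ and, since $\rho$ is even, $\int(\Theta^\pm-\Theta)=\pm\pi/T'$.

The functions $\Theta^\pm-\Theta$ are unchanged by convolution with a suitable Schwartz function with spectrum in $(-T_i,T_i)$. So Proposition \ref{prop:density} applies to them and gives
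\[\mu_i(\Theta^\pm-\Theta)=\pm\frac{\theta\,\M(A_i)}{(2\pi)^n}\cdot\frac\pi{T'}.\]
By positivity, the left side of \eqref{eq:goal} is at most $\theta(2\pi)^{-n}\sum_i\pi\M(A_i)/T_i$. Refining the partition and letting $T_k\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\section{Questions and Comments}\label{sec:final}
\subsection{Periodic geodesics}
On a smooth manifold, the contribution of the periodic geodesics is an explicit oscillating function, built from their lengths and Maslov indices \cite{SV}. Theorem \ref{thmmain} bounds this contribution but does not identify it.

\begin{quest}
Does almost every periodic geodesic of an Alexandrov space have a Maslov index for which the smooth formula remains true?
\end{quest}

\subsection{Convex surfaces}
Our argument gives no rate in Corollary \ref{weylconj}, and its hypothesis can be hard to check.

\begin{quest}
Which convex surfaces have a set of periodic directions of positive measure? Can this happen if the curvature measure is purely atomic, with dense support?
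\end{quest}

\end{document}
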